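\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Sh}{\mathbb{S}}
\newcommand{\mc}{\mathcal}
\newcommand{\om}{\overline{\mathcal M}}
\newcommand{\Tate}{\Lambda\langle\lambda\rangle}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\epf}{ q.e.d.\medskip}
\newcommand{\step}[1]{\smallskip\noindent{\em #1}}

\begin{document}

\title{Ruan's conjecture on singular symplectic flops in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that flops of closed symplectic orbifolds preserve Gromov-Witten theory in every genus, up to analytic continuation over the Novikov field. The dimension, the weights, the centre and the singularities are arbitrary. We obtain the same conclusion for any two birational symplectic minimal models.
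\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ruan conjectured that a birational transformation which preserves the canonical class also preserves quantum cohomology, up to analytic continuation (\cite{R}). Li and Ruan proved this for smooth 3-folds (\cite{LR}). For algebraic varieties of higher dimension, the known cases include simple flops (\cite{LLW}, \cite{ILLW}), toric wall-crossings (\cite{CIJ}, see also \cite{CCL}), and the small quantum products of birational Calabi-Yau manifolds (\cite{Mc}).

Less is known in the symplectic category. Chen, Li and Zhao (\cite{CLZ}, building on \cite{CLZZ}) proved that the small orbifold quantum ring is preserved by the six-dimensional flops attached to the singularities
$$
W_r=\{x_1x_2=x_3^{2r}-x_4^2\}/\mu_r(a,-a,1,0),\qquad (a,r)=1.
$$
For symplectic manifolds, Cai (\cite{Cai}) has recently extended Iritani's genus zero blow-up formula (\cite{Ir2}). In this paper we remove from \cite{CLZ} the restrictions on the dimension, the singularities and the genus. No complex structure is assumed, even near the flopping locus.

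Let a circle act on a connected symplectic orbifold with proper moment map $h$. Let $X$ and $X'$ be the reductions at regular values $a<b$. For a fixed component $F$, let $k_F\in\Q$ be the sum of the weights on its normal bundle, with the convention that weights are positive at a minimum of $h$. We call $X'$ a {\em singular symplectic flop} of $X$ if $k_F=0$ whenever $a<h(F)<b$. Up to deformation, the flops of \cite{CLZ} are of this kind (\S\ref{s:Wr}).

The Gromov-Witten theory of an orbifold $X$, in all genera, is a direct sum of factors indexed by the local factors of its big quantum ring. We write $[X]$ for their formal sum, where two factors are identified if they are analytic continuations of each other (\S\ref{s:cont}). Our first main theorem is

\begin{theorem}\label{thmA}
For any two regular reductions $X$ and $X'$ as above,
$$
[X']=[X]+\sum_{a<h(F)<b}k_F\,[F].
$$
In particular, if $X'$ is a singular symplectic flop of $X$, then their big quantum rings, quantum connections and ancestor invariants of all genera are equivalent after analytic continuation of the factors.
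\end{theorem}

A birational map that preserves the canonical class may well be given by a chain of walls with $k_F\neq0$. The basic example is a map between minimal models. Our second main theorem treats this case with no condition on the walls. It is stated relative to a class $\eta$, which plays the role of a common contraction (\S\ref{s:bir}). The absolute case is $\eta=0$.

\begin{theorem}\label{thmB}
Let $X$ and $X'$ be closed symplectic orbifolds which are birational over $\eta$, and let $X$ be a minimal model over $\eta$.
\begin{enumerate}
\item The whole theory of $X$, in all genera, is an analytic continuation of a direct summand of the theory of $X'$.
\item If $X'$ is also a minimal model over $\eta$, this summand is the whole theory of $X'$. Moreover $\dim H^d_{CR}(X)=\dim H^d_{CR}(X')$ for all $d\in\Q$.
\end{enumerate}
\end{theorem}

As Coates and Ruan predicted (\cite{CoR}), the equivalences involve a change of coordinates and a Givental transformation. For the flops of \cite{CLZ} we show that both are trivial.

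\begin{theorem}\label{thmC}
Let $Y^s$ and $Y^{sf}$ be symplectic small resolutions, flops of each other, of an orbi-conifold whose singularities are $W_{r_1},\dots,W_{r_l}$. Let $\eta$ be the class of its symplectic form, perturbed to be rational. There is a graded isometry $\Psi:H^*_{CR}(Y^s)\to H^*_{CR}(Y^{sf})$ with the following property. For $k\ge1$, $2g-2+k>0$ and every $e$, the series of ancestor invariants
$$
\sum_{\eta\cdot\beta=e}\Big\langle\prod_{i=1}^k\alpha_i\bar\psi_i^{m_i}\Big\rangle^{Y^s}_{g,\beta}q^\beta,
\qquad
\sum_{\eta\cdot\beta=e}\Big\langle\prod_{i=1}^k\Psi(\alpha_i)\bar\psi_i^{m_i}\Big\rangle^{Y^{sf}}_{g,\Psi\beta}q^\beta
$$
are expansions of the same rational function.
\end{theorem}

The case $(g,k)=(0,3)$ gives the main theorem of \cite{CLZ}.

We state the limits of these results. In Theorems \ref{thmA} and \ref{thmB} the continuation is non-archimedean, as in \cite{KKPY}. We do not prove convergence over $\C$, so we do not obtain the constant symplectic transformation conjectured in \cite{CoR}. We use virtual localization and quantum Riemann-Roch as standard properties of the virtual class; \S\ref{s:quoted} says exactly what is quoted.

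The proof compares the equivariant theory of a cobordism with the theories of its fixed components. The use of shift operators and quantum Riemann-Roch for this purpose is due to Iritani (\cite{Ir2}), and the higher genus localization argument is Givental's (\cite{Gi1}). The sum $[X]$ is a version in all genera of the atoms of \cite{KKPY}. Our point is that the fixed components are exchanged by monodromy in the equivariant parameter. Theorem \ref{thmA} then follows from the invertibility of the Seidel element, and Theorem \ref{thmB} from a study of one generic orbit.

The paper is organized as follows. We recall orbifold Gromov-Witten theory in \S\ref{s:GW}, and give the geometric definitions in \S\ref{s:flops}. The equivariant theory of a cobordism is analysed in \S\ref{s:equiv} and \S\ref{s:orbit}. The theorems are proved in \S\ref{s:proofs}.

\section{Orbifold Gromov-Witten theory and Givental's transformations}\label{s:GW}

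\subsection{Orbifold Gromov-Witten invariants}
We follow \cite{CR} and \cite{AGV}. Let $X$ be a closed connected symplectic orbifold of dimension $2n$, possibly with a generic stabilizer. Put $H_X=H^*_{CR}(X;\C)$. We write $\deg$ for half of the age-shifted degree, and $\mu=\deg-n/2$. The parity of a class is that of its unshifted degree.

Call $\beta\in H_2(X;\Q)$ {\em effective} if it is a sum of classes which are represented by stable maps for every deformation of the symplectic form and every tame almost complex structure. Only effective classes carry invariants. Finitely many of them have area below a given bound.

Let $\tau=\sum\tau^a\phi_a$ be a formal even class. The classes
$$
\Omega^X_{\tau;g,k}(\alpha)=\sum_{\beta,l}\frac{Q^\beta}{l!}\,
\mathrm{st}_*\big(ev^*(\alpha\otimes\tau^{\otimes l})\cap[\om_{g,k+l}(X,\beta)]^{vir}\big)\in H^*(\om_{g,k})
$$
form a cohomological field theory (CohFT) with unit. Their integrals against monomials in the $\psi$-classes, for $k\geq1$, are the {\em ancestor invariants}. The big quantum product $*$ is defined by $\Omega_{0,3}$. The coefficients lie in the domain $\mc O_X$ spanned by homogeneous power series in the $q^\beta=Q^\beta e^{\tau\cdot\beta}$, with $\beta$ effective, and in the non-divisor coordinates $\tau^a$. Here $\deg q^\beta=c_1\cdot\beta$ and $\deg\tau^a=1-\deg\phi_a$.

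The fundamental solution $M=M_\tau(z)$ is defined by
$$
(M\alpha,\alpha')=(\alpha,\alpha')+\sum_{\beta,l}\frac{Q^\beta}{l!}
\Big\langle\alpha,\tau^{\otimes l},\frac{\alpha'}{z-\psi}\Big\rangle_{0,\beta}.
$$
We have $M1=1+\tau/z+O(z^{-2})$. For $\xi\in H^2(X)$, and with $\dagger$ the adjoint,
\begin{equation}\label{e:M}
z\partial_aM=M\circ\phi_a*,\quad (z\,\xi Q\partial_Q+\xi)M=M\circ\xi*,\quad M(-z)^\dagger M(z)=1.
\end{equation}
The quantum connection consists of the commuting operators
$$
\nabla_a=\partial_a+z^{-1}\phi_a*,\qquad \mc D=z\partial_z+\mu-z^{-1}E*,
$$
where $E=c_1(X)+\sum(1-\deg\phi_a)\tau^a\phi_a$. If $\tau=\sigma(t)$ depends on parameters $t^i$, we write $\nabla_i=\partial_i+z^{-1}\partial_i\sigma*$.

\subsection{Equivalence of theories}\label{s:Giv}
Let $\Omega'$ be a CohFT with unit on $V'$, and let $V$ be a module with a pairing and a vector $1$. Let $L:V[[z]]\to V'[[z]]$ be an even isomorphism with $L(-z)^\dagger L(z)=1$. Givental's transform $L^*\Omega'$ is the sum over stable graphs with $\Omega'$ at the vertices and the factors
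\begin{equation}\label{e:graph}
L(-\psi)\alpha,\qquad
\frac{\delta'-(L(-\psi)\otimes L(-\psi'))\delta}{\psi+\psi'},\qquad
\psi\,(1-L(-\psi)1)
\end{equation}
at the legs, at the edges, and at any number of additional points which are then forgotten. Here $\delta,\delta'$ are the inverse pairings. These transforms compose as the maps $L$ do (\cite{Gi1}, \cite{PPZ}).

We allow $L(0)1=c(1+v)$ with $c$ an invertible scalar, which is absorbed by the dilaton equation. The sum is then infinite through the insertions $-v\psi$. It converges provided that
\begin{equation}\label{e:conv}
\Omega'_{g,k+l}(\alpha,v^{\otimes l})\to0\quad(l\to\infty)\quad\mbox{in each cohomological degree.}
\end{equation}
By the dimension formula, this holds for a Gromov-Witten theory when $v$ is the sum of a class of positive degree and a class with topologically nilpotent coefficients. Condition \eqref{e:conv} is preserved by transforms $R=1+O(z)$, since a term of given degree involves boundedly many higher coefficients of $R$. This covers all the transforms below.

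\begin{defn}
A {\em theory} over a ring $A$ is a CohFT with unit on a free $A$-module $V$, together with a connection $(\nabla_i,\mc D)$ on $V[[z]]$ having poles at $z=0$. We take $\mc D$ modulo $z^{-1}A$. An {\em equivalence} is a map $L$ as above which intertwines the connections and for which $\Omega$ and $L^*\Omega'$ have the same ancestor invariants.
\end{defn}

The case $(g,k)=(0,3)$ shows that $\alpha\mapsto(L(0)1)^{-1}*L(0)\alpha$ is then an isomorphism of quantum rings.

\subsection{Localization and quantum Riemann-Roch}\label{s:quoted}
Besides the usual axioms and deformation invariance, we quote two formulas.

The first is virtual localization. For a torus action, the equivariant virtual class is the sum of the virtual classes of the fixed loci, divided by the Euler classes of their virtual normal bundles (\cite{GP}, \cite{CL}, \cite[\S5]{CR0}).

For the second, let $N\to F$ be a vector bundle with a fibrewise circle action of nonzero weights. On each sector of $F$, split $N$ formally into lines. Each line has a Chern root $\rho$, an equivariant weight $w=m\lambda$ and an age $\theta\in[0,1)$. Put $\Phi(x)=x\log x-x$, let $b_j$ be the Bernoulli polynomials, and set
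\begin{align*}
\mc G_\theta(x)&=\exp\Big(\frac{\Phi(x)}z+\Big(\frac12-\theta\Big)\log x+\sum_{j\ge2}\frac{b_j(\theta)}{j(j-1)}\Big(\frac zx\Big)^{j-1}\Big),\\
\Delta_F(z)&=\prod e^{-\Phi(w)/z}\,\mc G_\theta(w+\rho).
\end{align*}
The first expression is Stirling's series, so
\begin{equation}\label{e:gamma}
\mc G_\theta(x)=(x-\theta z)\,\mc G_\theta(x-z).
\end{equation}
Twist the theory of $F$ by the inverse equivariant Euler class of $N$. Quantum Riemann-Roch (\cite{CG}, \cite{Ts}) says that the twisted descendant potential is proportional to the quantization of $\Delta_F(-z)$ applied to the untwisted one. In terms of ancestors, there are an invertible formal map $\tau\mapsto\sigma$ and a power series $L$ in $z$ such that
\begin{equation}\label{e:QRR}
M^{tw}_\tau=\Delta_FM^F_\sigma L,
\end{equation}
and $\Omega^{tw}_\tau$ has the same ancestor invariants as $L^*\Omega^F_\sigma$. At $Q=\tau=0$, equation \eqref{e:QRR} gives
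\begin{equation}\label{e:init}
\sigma=-\sum\rho\log w+(\mbox{classes of degree}\ge2),\quad L(0)1=\prod(w+\rho)^{-1/2}.
\end{equation}
The logarithms are interpreted by the divisor equation.

Both formulas are written out in the literature for symplectic manifolds and for projective stacks. We use them for symplectic orbifolds without repeating the construction of the virtual class. For \eqref{e:QRR}, note that a connection makes the pull-back of $N$ to any curve holomorphic. The Riemann-Roch calculation of \cite{Ts} then takes place on the universal orbicurve. It uses only the splitting and forgetting axioms of the virtual class.

\subsection{Splitting along idempotents}
Let $\Omega$ be a Gromov-Witten CohFT, equivariant or not, at a point $\sigma(t)$. Assume that its coefficients have been extended to a ring $A$ on which the $\partial_i$ act, and that the $\partial_i\sigma$ span the even part of the state space $V$. Part (1) below is the classical splitting lemma (compare \cite{HMT}). In the semisimple case, part (2) is contained in \cite{Te}. We include proofs.

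\begin{lemma}\label{l:split}
Let $1=\sum e_j$ be a sum of orthogonal idempotents.
\begin{enumerate}
\item There is a unique decomposition $V[[z]]=\bigoplus V_j$, preserved by the $z\nabla_i$, with $V_j\equiv e_jV$ modulo $z$. It is orthogonal. It is respected by every operator which commutes with the $\nabla_i$ and has the form $\partial+C(z)$ or $C(z)e^{z\partial}$, with $\partial$ a derivation.
\item There is $R=1+O(z)$ with $R(-z)^\dagger R(z)=1$ and $RV_j=e_jV[[z]]$. For any such $R$ we have $\Omega=R^*(\bigoplus\Omega_j)$, where $\Omega_j$ is a CohFT on $e_jV$.
\end{enumerate}
\end{lemma}

\pf (1) Choose an $A$-linear combination $\xi$ of the $\partial_i$ with $\xi\sigma=\sum je_j$. The commutator with $\xi\sigma*$ is invertible on off-diagonal matrices. So successive gauge transformations $1+z^kg_k$ make $\nabla_\xi$ block diagonal. By flatness, the lowest off-diagonal coefficients of the $\nabla_i$ then commute with $\xi\sigma*$, hence vanish. The same argument applies to the off-diagonal part of any operator as in the statement. Applied to the projectors and their adjoints, it gives uniqueness and orthogonality.

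(2) Take any $R_0=1+O(z)$ with $R_0V_j=e_jV[[z]]$. It carries the pairing to a block diagonal one, given by a matrix $1+O(z)$. Multiplying $R_0$ by the square root of this matrix gives $R$. Call a class of $(R^{-1})^*\Omega$ {\em mixed} if it has insertions from two different blocks. We must show that mixed classes vanish.

\step{Genus zero.} Shift $\Omega$ by a formal point of $V$, odd coordinates included, and apply (1) to this family. By uniqueness its decomposition extends the given one. So each tangent space of Givental's Lagrangian cone is the sum of its intersections with the fixed spaces $V_j[z^{-1}]$, and the cone is a product. Givental's transforms act linearly on cones (\cite{Gi2}). Hence the genus zero potential of $(R^{-1})^*\Omega$ has no mixed terms. The strata span the homology of $\om_{0,k}$, so the mixed classes vanish.

\step{Higher genus.} Suppose that $g\geq1$ is the least genus with a nonzero mixed class, and that $d$ is the least degree in which one occurs. Write $\gamma$ for the degree $d$ part of the mixed classes of genus $g$. By the splitting axioms, $\gamma$ vanishes on all boundary divisors except
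$$
D_I=\om_{g,k-|I|+1}\times\om_{0,|I|+1}.
$$
On $D_I$ it equals $\gamma\otimes1$, with the insertions in $I$ replaced by their product.

Let $\overline C_k$ be Hassett's space of curves with $k$ points of small weight (\cite{Ha}), and let $C_k$ be the locus of smooth curves. The map $\om_{g,k}\to\overline C_k$ is a composition of blow-ups with smooth centres. Each exceptional divisor is the product of the centre with $\PP^{|I|-2}$, and is dominated factor by factor by $D_I$. Therefore $\gamma$ descends to $\overline C_k$. It vanishes on smooth proper spaces covering $\overline C_k\setminus C_k$. By \cite[8.2.7]{De} it vanishes on $\overline C_k\setminus C_k$ itself, so it comes from $H^d_c(C_k)$.

Let $\alpha_1\in e_1V$ and $\alpha_2\in e_2V$, and take $m>d$. The space $C_{k+m}$ is the $m$-th fibre power of the universal curve $\pi$ over $C_k$. Let $s_1,s_2$ be the first two sections of $\pi$. The pull-back of $\gamma(\alpha,e_1^{\otimes m})$ by $(s_{i_1},\dots,s_{i_m})$ is $\gamma(\alpha)$ if all indices are 1, and is zero otherwise. Hence
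$$
\gamma(\alpha)=(s_1^*-s_2^*)^{\otimes m}\gamma(\alpha,e_1^{\otimes m}).
$$
The fibres of $\pi$ are connected, so $s_1^*-s_2^*:R\pi_*\C\to\C$ factors through $\tau_{\ge1}R\pi_*\C$. Its $m$-th tensor power thus factors through a complex in degrees $\geq m$, and kills $H^d_c(C_{k+m})$. So $\gamma=0$, a contradiction.\epf

\section{Singular symplectic flops and birational cobordisms}\label{s:flops}

\subsection{Cobordisms and minimal models}\label{s:bir}
A class $\eta\in H^2(X;\Q)$ is a {\em limit class} if $\eta=\lim_{\varepsilon\to0}[\omega_\varepsilon]$ for a path of symplectic forms starting at the given one. Then $\eta\cdot\beta\ge0$ for effective $\beta$. We call $\beta$ {\em extremal} if $\eta\cdot\beta=0$. Keeping only extremal classes gives a quotient $\mc O^\eta_X$ of $\mc O_X$ and the {\em extremal} quantum product. The class $\eta=0$ is always a limit class.

\begin{defn}\label{d:cob}
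Let $B$ be a closed Hamiltonian $S^1$-orbifold. A class $\eta$ on $B$ is {\em basic} if it is the limit class of a path of invariant forms having moment maps whose oscillation tends to zero.

Let $X_+$ and $X_-$ be the minimum and the maximum of the moment map. Suppose that they have trivial generic stabilizers, and that their normal bundles are line bundles of weights $1$ and $-1$. For basic $\eta$, we then call $B$ a {\em cobordism over $\eta$} between $X_+$ and $X_-$.

Two orbifolds with limit classes are {\em birational over $\eta$} if they are joined by a finite chain of such cobordisms and of deformations, matching the limit classes.
\end{defn}

For $\eta=0$ this is the orbifold form of the birational equivalence of \cite{GS} and \cite{HLR}. Cobordisms arise by symplectic cutting at two regular levels. If the two levels tend to one critical level, the limit class is that of the singular reduced space.

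\begin{defn}
$X$ is a {\em minimal model over $\eta$} if its singularities are canonical, that is, all twisted sectors have age $\ge1$, and if $c_1(X)\cdot\beta\le0$ for all extremal $\beta$ with a nonzero genus zero invariant.

Let $\chi_0:H_X\to\C$ be the projection to the untwisted $H^0$. We call $X$ {\em non-uniruled over $\eta$} if $\chi_0$ is a character of the even extremal quantum algebra.
\end{defn}

The second condition says that the genus zero invariants with a point insertion and even insertions vanish in all nonzero extremal classes.

The condition on ages cannot be dropped from Theorem \ref{thmB}. A 2-torus is birational to a 2-torus with one orbifold point. Neither contains a rational curve, yet their Betti numbers differ.

\begin{lemma}\label{l:min}
If $X$ is a minimal model over $\eta$, then the extremal product $\alpha*\alpha'$ lies in degrees $\ge\deg\alpha+\deg\alpha'$. Hence $X$ is non-uniruled over $\eta$, and $\chi_0$ is the only character.
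\end{lemma}

\pf Consider a term of class $\beta$ with additional insertions $\phi_{a_j}\neq1$. Its degree is
$$
\deg\alpha+\deg\alpha'+\sum(\deg\phi_{a_j}-1)-c_1\cdot\beta.
$$
All even basis classes other than $1$ have degree $\geq1$. The claims follow.\epf

\subsection{Analytic continuation}\label{s:cont}
Consider monomials $Q^\beta t^I$ whose exponents $\gamma=(\beta,I)$ run over a finite-dimensional $\Q$-vector space $\Gamma$. We write them as $Q^\gamma$. Fix an injective linear form $\Gamma\to\mathbb R$, the {\em energy}, which is positive on the $t^i$. Fix also a rational form $\eta$ which vanishes on the $t^i$. Take the series $\sum_{\eta(\gamma)=0}c_\gamma Q^\gamma$ with finitely many terms below each energy. With coefficients in $\C$, in $\C[\lambda]$, and in an algebraic closure of $\C(\lambda,\log\lambda)$, they form rings
$$
\Lambda\subset\Tate\subset\LL.
$$
The fields $\Lambda$ and $\LL$ are complete and algebraically closed. The Tate algebra $\Tate$ is a principal ideal domain. It is the ring of analytic functions on the disc $|\lambda|\le1$ over $\Lambda$.

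Let $\KK\subset\LL$ be the algebraic closure of $\mathrm{Frac}\,\Tate$, and let $\mathrm{Gal}$ be its Galois group. An element of $\KK$ is the expansion along $|\lambda|=1$ of one branch of a meromorphic function on a connected finite cover of the disc. The group $\mathrm{Gal}$ continues it to the other branches. It commutes with $\partial_i$ and $\partial_\lambda$.

We scale $\eta$ to be integral on curve classes, and choose a monomial $y$ with $\eta(y)=1$. If $\eta=0$, the variable $y$ is to be ignored.

A {\em dominant point} of $X$ is a homomorphism $\mc O_X\to\LL[[y]]$ which substitutes a series $\sigma$ for $\tau$, and monomials of the same $\eta$-degree for the $Q^\beta$. We require that $\mc O^\eta_X\to\LL$ be injective and that the $\partial_i\sigma$ span the even cohomology.

A {\em factor} of $X$ over $\eta$ is a maximal ideal of the even extremal quantum algebra over $\mathrm{Frac}\,\mc O^\eta_X$. Its {\em multiplicity} is the degree of its residue field. At a dominant point the even quantum algebra is a product of local rings, one for each character modulo $y$. Lemma \ref{l:split} splits the theory accordingly. A factor of multiplicity $d$ accounts for $d$ of the summands, which we call its {\em branches}.

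\begin{defn}\label{d:cont}
Two factors, of possibly different orbifolds, are {\em direct analytic continuations} of each other if there are a theory $\Theta$ over $\KK[[y]]$ and $\mathfrak g\in\mathrm{Gal}$ such that $\Theta$ is equivalent over $\LL[[y]]$ to a branch of the first, and $\mathfrak g\Theta$ to a branch of the second. {\em Analytic continuation} is the equivalence relation so generated.

We let $[X]$ be the sum of the factors of $X$ with their multiplicities, in the $\Q$-vector space freely generated by the equivalence classes.
\end{defn}

If $X$ is non-uniruled over $\eta$, we call $\ker\chi_0$ its {\em principal factor}. For a minimal model it is the whole theory, by Lemma \ref{l:min}.

\subsection{The flops of type $W_r$}\label{s:Wr}
Let $(Z,\omega)$ be the orbi-conifold of Theorem \ref{thmC}. Its small resolutions carry the usual forms $\pi^*\omega+\varepsilon\kappa$, where $\kappa$ is closed and is K\"ahler near the exceptional curves.

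\begin{prop}\label{p:Wr}
After a deformation, $X_+=Y^s$ and $X_-=Y^{sf}$ are minimal models over $\eta$, and are joined by a cobordism $B$ over $\eta$ with the following properties.
\begin{enumerate}
\item The interior fixed components are points with $k_F=0$.
\item There is an open set $X^\circ$, common to $X_\pm$, whose complements are finite unions of spheres avoiding the orbifold points. Over $X^\circ$, $B$ is $\PP(N\oplus\C)$ for a line bundle $N$ on the coarse space.
\item For a suitable invariant almost complex structure $J$, every extremal stable map meeting this bundle lies in a fibre. Moreover $J$ is tamed by a form in the class $\eta+\varepsilon c_1(B)$.
\end{enumerate}
\end{prop}

\pf As in \cite{LR}, we first deform to ordinary double points. In the equations of $W_r$ and of its resolutions, replace $x_3^r$ by $x_3^r-\nu$. Here $\nu$ is a small constant, cut off away from the singular point. This deforms both resolutions symplectically. The new hypersurface has $r$ nodes, at $x_1=x_2=x_4=0$, $x_3^r=\nu$, and $\mu_r$ permutes them freely. The fixed points $(0,0,0,\pm\nu)$ of $\mu_r$ are smooth points of it. So we may assume that $Z$ has only nodes and isolated quotient points of ages $>1$. We perturb $\omega$ away from the nodes to make it rational. Let $X^\circ$ be the complement of the nodes.

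Approximating $[\kappa]$ by a rational class gives a line bundle $N$ on the coarse space of $Y^s$ with positive degree on every exceptional curve. Consider a node where this degree is $d$. Let $(\C^*)^2$ act on $(u,v,\xi_+,\xi_-)\in\C^2\times\C^2\times\C\times\C$ with weights
$$
(1,0),\quad(-1,0),\quad(d,1),\quad(0,1).
$$
Take the quotient for the anticanonical character $(d,2)$. It is an orbifold, and the functions $u_iv_j$ map it to the node with relatively ample anticanonical class. The divisors $\xi_\pm=0$ are the two small resolutions. Away from the node it is $\PP(N\oplus\C)$. Gluing gives $\pi:B\to Z$.

The circle scales $\xi_+$. Its only other fixed points are $u=v=0$, with weights $(-1,-1,1,1)/d$. Choose $J$ integrable over the nodes and such that $\pi$ is pseudo-holomorphic. A partition of unity on $Z$ gives an invariant curvature form $\kappa'$ for $c_1(B)$, which is K\"ahler over the nodes and positive on all fibres. For small $\varepsilon$, the forms $\pi^*\omega+\varepsilon\kappa'$ tame $J$ and restrict to the usual forms on $X_\pm$. Finally, $c_1(X_\pm)$ vanishes on the exceptional curves.\epf

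\section{Equivariant Gromov-Witten theory of a cobordism}\label{s:equiv}

In this section $B$ is any closed Hamiltonian $S^1$-orbifold with a basic class $\eta$. We replace the circle by a finite cover which acts trivially on every fixed orbifold $F$. This multiplies all weights by one integer and makes them integral.

The equivariant cohomology $H_B$ is free over $\C[\lambda]$. Choose a homogeneous basis, and put $t=\sum t^i\phi_i$, summed over its even elements. In \S\ref{s:cont} we let $\beta$ run over $H_2(B;\Q)$, with the energy given by a generic invariant symplectic form. Invariant spheres have $\eta$-degree zero, because their areas are multiples of differences of the moment map. The equivariant theory $\Omega^B$ at $t$ is defined over $\Tate[[y]]$. Put
$$
\mc D_0=z\partial_z+\lambda\partial_\lambda+\mu-z^{-1}\Big(c_1^{S^1}(B)+\sum(1-\deg\phi_i)t^i\phi_i\Big)*.
$$

\subsection{Localization via the circle action}
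The coefficients of $M^B$ are rational in $z$. We expand them at $z=0$.

\begin{prop}\label{p:loc}
There are dominant points $\sigma_F$ and an isomorphism $L=\bigoplus L_F:H_B[[z]]\to\bigoplus H_F[[z]]$ over $\LL[[y]]$ such that
\begin{equation}\label{e:fact}
(M^B\alpha)|_F=\Delta_FM^F_{\sigma_F}L_F\alpha,
\end{equation}
and $\Omega^B$ has the same ancestor invariants as $L^*(\bigoplus\Omega^F_{\sigma_F})$. The map $L$ intertwines the $\nabla_i$. Modulo scalar multiples of $z^{-1}$,
\begin{equation}\label{e:euler}
L_F\,\mc D_0=\big(\mc D^F+\lambda(\partial_\lambda+z^{-1}\partial_\lambda\sigma_F*)\big)L_F.
\end{equation}
\end{prop}

\pf A fixed stable map consists of vertices, which are the maximal connected subcurves mapped to the fixed locus, and of chains of covers of invariant spheres. A vertex contributes the twisted virtual class of its component $F$. A cover has at most two special points, so stabilization contracts it.

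Group the terms of the localization formula by the vertices that survive stabilization. Then $\Omega^B$ is a sum over stable graphs with twisted descendant classes at the vertices. The contracted trees give a leg factor, an edge factor, and a factor $\epsilon(\psi)$ for trees with no retained marked point. We include the insertion $t$ in $\epsilon$. These factors are independent of $g$ and $k$.

The same trees occur when we localize a genus zero invariant with an insertion $1/(-z-\psi)$. If that marked point lies on a vertex, $\psi$ is nilpotent and only negative powers of $z$ occur. If it lies on a cover, the term is regular at $z=0$, and $1/(-z-\psi)$ is the factor for smoothing a node. Writing $[\ ]_+$ for the part with nonnegative powers, the three factors are therefore
\begin{gather*}
[M^B(-z)\alpha]_+,\qquad
\Big[\frac{\delta-(M^B(-z)\otimes M^B(-z'))\delta}{z+z'}\Big]_{+},\\
\epsilon(z)=z-[zM^B(-z)1]_+.
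\end{gather*}
The negative part of $M^B(-z)\alpha$ is the twisted two-point function with background $\epsilon$, applied to the leg factor. By the Dijkgraaf-Witten formula (see \cite{Gi2}), $\epsilon$ may be replaced here by a primary background $\tau$. Hence $M^B=M^{tw}_\tau L'$ with $L'$ a power series in $z$. By \eqref{e:M}, $L'(-z)^\dagger L'(z)=1$.

Passing from descendants to ancestors at $\tau$ replaces an insertion $a(z)$ by $[M^{tw}_\tau(-z)^{-1}a(z)]_+$ (\cite{KM}). Apply this to the leg factor, to the edge factor and to $\epsilon-\tau$. The results are exactly the factors \eqref{e:graph} for $L'$. So $\Omega^B=L'^*\Omega^{tw}_\tau$. Composing with \eqref{e:QRR} gives $\sigma_F$, $L$ and \eqref{e:fact}. All their terms have nonnegative energy, and the terms of energy zero satisfy \eqref{e:init}.

We check dominance. At $Q=0$ we have $\tau=t|_F$. So $t\mapsto\sigma_F$ is a formal submersion, by the localization theorem in cohomology. Substitution into a homogeneous series converges, since for fixed $\beta$ such a series is polynomial in the coordinates of classes of degree $>1$, at each order in the others. Let $\sum q^\beta f_\beta\in\mc O_F^\eta$ be nonzero. The term of its image of least area in $Q$ is a finite sum $\sum e^{\sigma_F\cdot\beta}f_\beta(\sigma_F)|_{Q=0}$. This is nonzero, because distinct exponentials are linearly independent.

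By \eqref{e:M} and \eqref{e:fact}, $L$ intertwines the $\nabla_i$. It also intertwines the connections in the Novikov directions, up to the scalar $z^{-1}$ times the weight of the divisor class at $F$. The operators $M^B$, $M^F$ and $\Delta_F\prod w^{-\rho/z}$ are homogeneous. A factorization into $1+O(z^{-1})$ and a power series is unique. So $\sigma_F+\sum\rho\log w$ is homogeneous of degree 1, and $L$ intertwines the grading operators. Subtract from these the connections along the grading vector field in $Q$ and $t$. This gives \eqref{e:euler}.\epf

In particular, $\phi_i\mapsto(\partial_i\sigma_F)_F$ identifies the even quantum algebra of $B$ with the product of those of the $F$.

\subsection{The shift operator}
For $s\in\LL^*$ put
$$
c(s)=s\exp\Big(\sum_{j\ge1}\frac{(-z)^j}{(j+1)!}\,\partial_\lambda^{j-1}\frac{\partial_\lambda s}{s}\Big).
$$
Then $c(ss')=c(s)c(s')$. For a matrix $A$ and a scalar $a$, whenever the series converge,
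\begin{equation}\label{e:c}
\exp(-z\partial_\lambda+A+a)=c(e^a)\exp(-z\partial_\lambda+A).
\end{equation}

\begin{prop}\label{p:shift}
There is an operator $\Sh=C(z)e^{-z\partial_\lambda}$ on $H_B[[z]]$ which commutes with the $\nabla_i$, such that $C$ and $C^{-1}$ have entries in $\Tate[[y,z]]$, and
$$
L_F\,\Sh=c(s_F)\exp(-z\partial_\lambda-\partial_\lambda\sigma_F*)\,L_F,\qquad s_F=Q^{\beta_F}\prod(m\lambda)^m.
$$
Here $m$ runs over the normal weights of $F$, and $\eta\cdot\beta_F=0$.
\end{prop}

\pf We follow \cite{Ir1} and keep track of the ages. The Seidel space $B\times_{S^1}S^3\to\PP^1$ carries an action of a 2-torus with parameters $(\lambda,z)$. The torus acts on the fibres over $0$ and $\infty$ through $\lambda$ and $\lambda-z$. The tangent weight of the base at $0$ is $-z$. The class $t$ extends equivariantly to this space.

Count stable maps in section classes, with one marked point over $\infty$, one over $0$, and any number of insertions $t$. Measure classes from the section through the minimum. This defines $\Sh$. Its coefficients are integrals over compact moduli spaces, so they are polynomials in $\lambda$ and $z$.

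A fixed map consists of curves in the two fibres and one horizontal component in some $F\times\PP^1$. The fibre curves give the fundamental solutions. So
$$
M^B\,\Sh=\mc S\,M^B,
$$
where $\mc S$ is the contribution of the horizontal components. Their class $\beta_F$ has area proportional to $h(F)-\min h$, so $\eta\cdot\beta_F=0$.

A horizontal component has inverse monodromies at $0$ and $\infty$, and moves in the corresponding sector of $F$. Apart from the normal bundle of $F$, it contributes as for the trivial action, namely the identity. Consider a normal line with data $(\rho,w=m\lambda,\theta)$. It descends to a line bundle on the coarse $\PP^1$ with weight $w-(m+\theta)z$ at $\infty$. The weight at $0$ is $w+(1-\theta)z$ if $\theta\ne0$, and $w$ if $\theta=0$. Take $e(H^1)/e(H^0)$, and when $\theta=0$ multiply by the factor $w+\rho$ from the localized pairing. In both cases we get
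$$
\prod_{j=0}^{m-1}(w+\rho-(j+\theta)z)\quad(m>0),\qquad
\prod_{j=1}^{-m}\frac1{w+\rho+(j-\theta)z}\quad(m<0).
$$
By \eqref{e:gamma} this is $\mc G_\theta(w+\rho)/\mc G_\theta(w+\rho-mz)$. Hence
$$
\mc S\,\Delta_F=\Delta_F\,c(s_F)\,e^{-z\partial_\lambda}.
$$
Now use \eqref{e:fact} and $z\partial_\lambda\circ M^F_{\sigma_F}=M^F_{\sigma_F}\circ(z\partial_\lambda+\partial_\lambda\sigma_F*)$. The exponential converges, because $\partial_\lambda\sigma_F$ is nilpotent modulo positive energy.

The operator $\mc S$ is independent of $t$, so $\Sh$ commutes with the $\nabla_i$. The opposite circle action gives $\mc S^{-1}$ up to a monomial of $\eta$-degree zero. This proves the claim about $C^{-1}$.\epf

On even classes $C(0)$ is multiplication by the {\em Seidel element} $s=C(0)1$. It is a unit of the quantum algebra over $\Tate[[y]]$.

\subsection{Monodromy of the factors}
Let $\chi$ be a character of the even quantum algebra of $B$ modulo $y$. Its values on the $\phi_i$ lie in $\KK$. It factors through a unique fixed component $F(\chi)$, and determines a branch of a factor $\mathfrak a(\chi)$ of $F(\chi)$. Every branch at the points $\sigma_F$ arises exactly once.

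\begin{prop}\label{p:gal}
For $\mathfrak g\in\mathrm{Gal}$, the factors $\mathfrak a(\chi)$ and $\mathfrak a(\mathfrak g\chi)$ are direct analytic continuations of each other. The term of least energy in $\chi(s)$ is $s_{F(\chi)}$.
\end{prop}

\pf Apply Lemma \ref{l:split} to $\Omega^B$ over $\KK[[y]]$. We get a summand $V_\chi$, preserved by $\Sh$, and a CohFT $\Theta_\chi$. Apply the lemma also to $F=F(\chi)$. By uniqueness, $L$ carries $V_\chi$ onto the corresponding summand for $F$. So the transform relating the two split CohFTs is block diagonal. Its block for $\chi$ identifies the ancestor invariants and the $\nabla_i$ of $\Theta_\chi$ with those of the branch.

It remains to define $\mc D$ on $V_\chi$ over $\KK[[y]]$. The scalar $a=\chi(\partial_\lambda\sigma_F)$ has positive energy. Proposition \ref{p:shift} gives
\begin{equation}\label{e:seidel}
\chi(s)=s_Fe^{-a},
\end{equation}
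which is the last assertion. By \eqref{e:c}, on $V_\chi$ we have
$$
c(\chi(s))^{-1}\Sh=L_F^{-1}e^{-Y}L_F,\qquad Y=z\partial_\lambda+(\partial_\lambda\sigma_F-a)*.
$$
On this summand $Y$ is nilpotent modulo $(y,z)$. So the logarithm of the left side converges $(y,z)$-adically, and equals $-L_F^{-1}YL_F$. Set
$$
\mc D=\mc D_0+\lambda z^{-1}\log\big(c(\chi(s))^{-1}\Sh\big).
$$
This is defined over $\KK[[y]]$, and corresponds to $\mc D^F$ by \eqref{e:euler}. The construction uses only $\chi$, the choice of $R$, and data fixed by $\mathrm{Gal}$. So $\mathfrak g\Theta_\chi$ is the theory built from $\mathfrak g\chi$ and $\mathfrak gR$.\epf

\section{Results on a generic orbit}\label{s:orbit}

Now let $B$ be a cobordism over $\eta$. In this section we work modulo $y$, and rescale $\lambda$ so that the normal weights of $X_\pm$ are $\pm\lambda$. We write $\sigma_\pm,L_\pm$ for the data of Proposition \ref{p:loc} at $X_\pm$.

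A generic gradient sphere $f$ joins smooth points $x_\pm\in X_\pm$ and has equivariantly trivial normal bundle. So it has an invariant neighbourhood which is the product of $\PP^1$ and a ball. We take the almost complex structure to be a product there. Put
$$
J_\pm=(M^B1)|_{x_\pm}.
$$

\subsection{A criterion for uniruledness}
Call a series $A=1+(\mbox{positive energy})$ {\em exponential} if all coefficients of $z\log A$ are regular at $z=0$.

\begin{lemma}\label{l:exp}
$X_\pm$ is non-uniruled over $\eta$ if and only if $J_\pm$ is exponential. In this case $z\log J_\pm|_{z=0}=\chi_0(\sigma_\pm)$.
\end{lemma}

\pf We drop the sign. By \eqref{e:fact}, $(M^B\alpha)|_x$ equals $\chi_0(M_\sigma L\alpha)$ times an invertible power series in $z$.

If $X$ is non-uniruled, then $\alpha*[pt]=\chi_0(\alpha)[pt]$ for even $\alpha$. By \eqref{e:M} we get $M_\sigma[pt]=e^{\chi_0(\sigma)/z}[pt]$, and dually $\chi_0M_\sigma=e^{\chi_0(\sigma)/z}\chi_0$. So $J$ is exponential, with the stated leading term.

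Conversely, suppose that $J$ is exponential, and let $u=z\log J|_{z=0}$. Then $e^{-u/z}z\partial_iJ=e^{-u/z}(M^B\phi_i)|_x$ is regular. Since $L$ is onto, $e^{-u/z}\chi_0M_\sigma$ is regular on even classes. It is also $\chi_0+O(z^{-1})$, so it equals $\chi_0$. Differentiating gives $\chi_0(\partial_i\sigma*\alpha)=\partial_iu\,\chi_0(\alpha)$. As $\sigma$ is dominant, $\chi_0$ is a character.\epf

\subsection{Comparison with $\PP^1$}

\begin{lemma}\label{l:P1}
If one of $J_\pm$ is exponential, so is the other. In this case $(J_+,J_-)=M^{\PP^1}1$, evaluated at the point $t|_f$.
\end{lemma}

\pf In the localization formula for $J_\pm$, poles at $z\ne0$ arise only when the marked point lies on a cover of an invariant sphere through $x_\pm$. This sphere must be $f$. Its normal bundle is trivial, so its covers contribute as they do for $\PP^1$. Hence the nonzero poles of $J_\pm$ are simple and lie at $z=\mp\lambda/d$, with
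\begin{equation}\label{e:rec}
\mathrm{Res}_{z=\mp\lambda/d}\,J_\pm=c^\pm_d(\lambda)\,Q^{df}\,J_\mp|_{z=\mp\lambda/d}.
\end{equation}
The coefficients $c^\pm_d$ are those of $\PP^1$. Also, the expansion of $J=(J_+,J_-)$ at $z=\infty$ has coefficients in
$$
H_{\PP^1}=\{(a,b)\in\C[\lambda]^2\mid a\equiv b\bmod\lambda\}.
$$
For any pair with these properties, the term of least energy has no nonzero poles. It therefore lies in $H_{\PP^1}[z^{\pm1}]$.

\step{Step 1.} Let $I=M^{\PP^1}1$ at $t=0$. Let $\mc S_+$ be the operator $\mc S$ for $\PP^1$, and put $\mc S_-=Q^f\mc S_+^{-1}$. Explicitly,
$$
(\mc S_\pm A)_\pm=\pm\lambda\,A_\pm(\lambda\mp z),\qquad
(\mc S_\pm A)_\mp=\frac{Q^f}{z\mp\lambda}\,A_\mp(\lambda\mp z).
$$
Each $\mc S_\pm^kI$ is the image under $M^{\PP^1}$ of a class polynomial in $\lambda$ and $z$. So it has the properties above. The energy zero terms of $I$ and of the $\mc S_\pm^kI$, $k\ge1$, form a basis of $H_{\PP^1}[z^{\pm1}]$ over $\C[z^{\pm1}]$. By induction on the energy, $J=G(\mc S_+,\mc S_-)I$. Here $G=1+(\mbox{positive energy})$ has coefficients in $\C[z^{\pm1}][\mc S_+,\mc S_-]$, and is taken modulo $\mc S_+\mc S_-=Q^f$.

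\step{Step 2.} We claim that $J_+$ is exponential if and only if $z\log G$ has no negative powers of $z$. The same will hold for $J_-$ by symmetry, and the first assertion follows.

On the $+$ component, $\mc S_+$ acts by $T:A\mapsto\lambda A(\lambda-z)$, and $\mc S_-$ by $Q^fT^{-1}$. This substitution is injective. It turns $\log G$ into a series $P=\sum Q^\gamma P_\gamma(T,z)$ of positive energy, where the $P_\gamma$ are Laurent polynomials. We have $J_+=e^PI_+$, and $I_+$ is exponential by Lemma \ref{l:exp} for $\PP^1$.

Suppose that $zP$ is regular. Put $A_r=e^{rP}I_+$, so that
$$
\partial_r(z\log A_r)=(zPA_r)/A_r.
$$
If $z\log A_r$ is regular up to some energy, then so is $A_r(\lambda-kz)/A_r(\lambda)$, and hence $(T^kA_r)/A_r$. Since $P$ has positive energy, induction shows that $A_r$ is exponential.

Otherwise, let $Q^\gamma P_\gamma$ be the first term with a pole of order $k\geq2$, and let $p(T)z^{-k}$ be its leading part. The earlier terms give an exponential series, by the previous case. So the coefficient of $Q^\gamma$ in $\log J_+$ has leading part $p(\lambda)z^{-k}\ne0$. This proves the claim.

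\step{Step 3.} The pairs $J$ and $M^{\PP^1}_{t|_f}1$ both satisfy \eqref{e:rec}, are both exponential, and are both $1+t/z+O(z^{-2})$. So the first term of their difference has at most a simple pole at $0$, has no other pole, and is $O(z^{-2})$ at infinity. It must vanish.\epf

\begin{theorem}\label{t:principal}
If one end of a cobordism is non-uniruled over $\eta$, then so is the other. Their principal factors are then direct analytic continuations of each other.
\end{theorem}

For the first assertion when $\eta=0$, compare \cite{HLR} and \cite{CDH}.

\medskip
\pf The first assertion follows from the two lemmas. The principal factors correspond to the characters $\chi_\pm(\phi_i)=\partial_i\chi_0(\sigma_\pm)$ of $B$. By the lemmas, these are obtained by restricting to $f$ and applying the two characters of the quantum algebra of $\PP^1$. That algebra is generated by $p=[x_+]$, with the relation
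\begin{equation}\label{e:quad}
p(p-\lambda)=Q^fe^{t\cdot f}.
\end{equation}
The right side is a unit of the integrally closed ring $\Tate$. So a root lying in its fraction field would be a unit of $\Tate$, and would have a constant leading coefficient. But the root $\chi_+(p)$ has leading coefficient $\lambda$. Hence \eqref{e:quad} is irreducible, and $\chi_-=\mathfrak g\chi_+$ for some $\mathfrak g\in\mathrm{Gal}$. Now apply Proposition \ref{p:gal}.\epf

\section{Proof of the main theorems}\label{s:proofs}

\subsection{Proof of Theorem \ref{thmA}}
Symplectic cutting at $a$ and $b$ gives a closed Hamiltonian orbifold $B$. Its fixed components are $X$ with $k_X=1$, $X'$ with $k_{X'}=-1$, and the $F$ between them. So Theorem \ref{thmA} is the case $\eta=0$ of

\begin{theorem}
For every closed Hamiltonian $S^1$-orbifold and every basic class $\eta$, we have $\sum_Fk_F[F]=0$.
\end{theorem}

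\pf Let $O$ be an orbit of $\mathrm{Gal}$ on the characters. The product $\prod_{\chi\in O}\chi(s)$ and its inverse lie in $\mathrm{Frac}\,\Tate$ and are integral over $\Tate$. So the product is a unit of $\Tate$, and its leading coefficient is a constant. By Proposition \ref{p:gal}, the leading coefficient of $\chi(s)$ is a nonzero multiple of $\lambda^{k_{F(\chi)}}$. Hence
$$
\sum_{\chi\in O}k_{F(\chi)}=0.
$$
By the same proposition, the class of $\mathfrak a(\chi)$ is constant on $O$. Summing over the orbits gives $\sum_Fk_F[F]=\sum_\chi k_{F(\chi)}[\mathfrak a(\chi)]=0$.\epf

\subsection{Proof of Theorem \ref{thmB}}
By Lemma \ref{l:min}, $X$ is non-uniruled over $\eta$ and its principal factor is its whole theory. Apply Theorem \ref{t:principal} along a chain from $X$ to $X'$. This proves everything except the equality of Betti numbers.

Consider $(V[[z]],\mc D)$ modulo $y$ for a principal factor. It is defined over $\mathrm{Frac}\,\mc O^\eta$, by Lemma \ref{l:split}(1). Suppose that $\mc D$ becomes regular singular with rational exponents after adding a scalar multiple of $z^{-1}$. The scalar is then unique, and we add it. There is a unique decreasing filtration of $V((z))$ by $\mc D$-invariant lattices $V^a$, $a\in\Q$, such that $zV^a=V^{a+1}$ and $\mc D-a$ is nilpotent on $\mathrm{gr}^a$. These are Deligne's canonical lattices. Put
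$$
n_a=\dim\mathrm{gr}^a\big(V[[z]]/zV[[z]]\big).
$$
The hypothesis on $\mc D$ and the numbers $n_a$ are invariant under equivalences, and under extensions and automorphisms of the ground field. So they are constant along the chain.

For a minimal model, Lemma \ref{l:min} shows that $E*$ is a scalar plus an operator which raises degrees by at least 1. So the hypothesis holds, and $V^a$ is spanned by the $z^k\alpha$ with $k+\deg\alpha-n/2\geq a$. Thus $n_a=\dim H^{2a+n}_{CR}$.\epf

\subsection{Proof of Theorem \ref{thmC}}
Take $B$ as in Proposition \ref{p:Wr}, and put $\rho=c_1(N)$. Let $r_\pm$ be the restrictions from $X_\pm$ to $X^\circ$. They are isomorphisms on the twisted sectors and on $H^{\le2}$. They are injective on $H^3$, with the same image as $H^3_c(X^\circ)$. Also $H^k_c(X^\circ)\cong H^k(X_\pm)$ for $k\ge4$. These identifications define a graded isometry $\Psi$ with $r_-\Psi=r_+$, which we suppress from now on.

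\step{Step 1: the coefficient ring.} We now keep $t$ formal, and replace ``modulo $y$'' by ``modulo $\mathfrak m=(y,t)$''. Fix an order in $\mathfrak m$. The coefficients of $\Omega^B$ and $\Sh$ are polynomial in $\lambda$ and $z$, so $c_1(B)\cdot\beta$ is bounded above on the classes which contribute. By Proposition \ref{p:Wr}(3), there are finitely many such classes.

Let $K$ be the field of rational functions in $p$ and in the $Q^\beta$ with $\eta\cdot\beta=0$. Put $\lambda=p-Q^f/p$. The two roots of \eqref{e:quad} at $t=0$ give embeddings $\iota_\pm:K\to\LL$. The proof of Proposition \ref{p:gal} now gives one theory $\Theta$ over $K[[y,t]]$, and equivalences $L_\pm$ from $\iota_\pm\Theta$ to the whole theories of $X_\pm$. We study $G=L_-L_+^{-1}$ over $\mc A[[y,t]]$, where $\mc A=\LL\otimes_K\LL$.

\step{Step 2: restriction to $X^\circ$.} Work modulo $\mathfrak m$. By Proposition \ref{p:Wr}, the restriction of $M^B$ over $X^\circ$ counts only fibre curves. So it is $M^{\PP^1}$ with $\lambda$ replaced by $\lambda+\rho$. Let $u_\pm,\ell_\pm$ denote $\sigma_\pm,L_\pm$ for $\PP^1$. Comparing the factorizations \eqref{e:fact} for $B$ and for $\PP^1$, we get
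\begin{align*}
r_\pm L_\pm\alpha&=\ell_\pm(\lambda+\rho)\,\alpha|_{\PP(N\oplus\C)},\\
r_\pm\sigma_\pm&=u_\pm(\lambda+\rho)-\Phi(\pm(\lambda+\rho))+\Phi(\pm\lambda).
\end{align*}
Over $\mc A$, the maps $\ell_\pm$ are two equivalences from one rank one theory to the theory of a point. Their ratio commutes with $z\partial_z$ and preserves the pairing. So it is an element of $\mc A$ with square 1, and is killed by $\partial_\lambda$. Multiplying $L_-$ by it does not change the graph sum. We may therefore assume that $r_-G=r_+$.

The Seidel element of $\PP^1$ is $p$. By \eqref{e:seidel}, the divisor parts of $\sigma_+$ and $\sigma_-$ are thus $-\rho\log\iota_+p$ and $\rho\log(Q^f/\iota_-p)$. A class $\beta\in H_2(X^\circ)$ has images $\beta_\pm$ in $B$, and $\beta_-=\beta_+-(\rho\cdot\beta)f$. So at the two ends $q^\beta$ takes the values $\iota_\pm$ of the same monomial
\begin{equation}\label{e:q}
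Q^{\beta_+}p^{-\rho\cdot\beta}.
\end{equation}

\step{Step 3: $G=1$ modulo $\mathfrak m$.} Both $U=G-1$ and $U(-z)^\dagger=G^{-1}-1$ have image in $\ker r_+\subset H^{\ge4}$. So $U$ maps $H^{\le2}$ to $H^{\ge4}$ and kills the other summands. In particular it raises degrees. Let $N_\pm$ be $E_\pm*$ minus its scalar part. It raises degrees, by Lemma \ref{l:min}. Since $G$ intertwines the operators $\mc D$,
$$
z\partial_zU+[\mu,U]=z^{-1}(N_--N_++N_-U-UN_+).
$$
Suppose that $U_d\neq0$ is the part of $U$ which raises degrees by the least amount $d>0$. Then $(z\partial_z+d)U_d$ is $z^{-1}$ times a constant matrix. This is impossible for a nonzero power series. Hence $U=0$ and $N_+=N_-$. Applying $N_\pm$ to 1, we see that $\sigma_+(0)$ and $\sigma_-(0)$ have the same components of degree $>1$.

\step{Step 4: $G=1$.} Let $\vartheta=y\partial_y+\sum t^i\partial_i$. The map $G$ intertwines the operators $\vartheta+z^{-1}A_\pm$, where $A_\pm=(\eta+\vartheta\sigma_\pm)*$. Modulo $\mathfrak m$, the $A_\pm$ are therefore equal to one nilpotent matrix $A_0$. If $G-1$ begins with a term $G_k$ of order $k$ in $\mathfrak m$, then
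$$
(k+z^{-1}\mathrm{ad}A_0)\,G_k=z^{-1}(A_{+,k}-A_{-,k}).
$$
So $G_k$ has only negative powers of $z$, and vanishes. Hence $G=1$, $A_+=A_-$, and $\sigma_+-\sigma_+(0)=\sigma_--\sigma_-(0)$.

\step{Step 5: the invariants.} The class $c_1(X_\pm)$ has a representative which vanishes near the exceptional curves. So $|c_1\cdot\beta|\le C\,\eta\cdot\beta$ on effective classes. Take the scalar $c$ of \S\ref{s:Giv} to be $\chi_0(L_\pm(0)1)$. By the dimension formula, \eqref{e:conv} then holds $\mathfrak m$-adically. Thus the graph sums are finite at each order in $\mathfrak m$, and can be inverted over $\mc A[[y,t]]$. Since $L_+=L_-$, the ancestor invariants of $X_+$ at $\sigma_+$ equal those of $X_-$ at $\sigma_-$.

An equality $a\otimes1=1\otimes b$ in $\mc A$ means that $a$ and $b$ come from one element of $K$. So these invariants are defined over $K[[y,t]]$. The same holds for $\sigma_\pm-\sigma_\pm(0)$, and for the components of $\sigma_\pm(0)$ of degree $>1$. As $\sigma_\pm$ is a submersion, we may substitute $t=t(y,\tau)$ over $K$ so that $\sigma_\pm=\sigma_\pm(0)+\tau$. Next we undo the shift by the components of $\sigma_\pm(0)$ of degree $>1$. This is a finite operation at each order in $y$, by the dimension formula. Finally we put $\tau=0$.

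The unit component of $\sigma_\pm(0)$ does not affect ancestor invariants, and the divisor component gives \eqref{e:q}. So the two series of Theorem \ref{thmC} are the expansions $\iota_\pm$ of one rational function.\epf

\begin{thebibliography}{CLZZ}

\bibitem[AGV]{AGV} D. Abramovich, T. Graber, A. Vistoli, Gromov-Witten theory of Deligne-Mumford stacks, Amer. J. Math. 130 (2008).

\bibitem[Cai]{Cai} J. Cai, The quartic threefold is symplectically irrational, arXiv:2605.29143.

\bibitem[CDH]{CDH} B. Chen, C.-Y. Du, J. Hu, Weighted-blowup correspondence of orbifold Gromov-Witten invariants and applications, Math. Ann. 374 (2019).

\bibitem[CL]{CL} B. Chen, A.-M. Li, Symplectic virtual localization of Gromov-Witten invariants, arXiv:math/0610370.

\bibitem[CLZZ]{CLZZ} B. Chen, A.-M. Li, Q. Zhang, G. Zhao, Singular symplectic flops and Ruan cohomology, arXiv:0804.3144.

\bibitem[CLZ]{CLZ} B. Chen, A.-M. Li, G. Zhao, Ruan's conjecture on singular symplectic flops, arXiv:0804.3143.

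\bibitem[CCL]{CCL} T.-C. Chen, J.-H. Chong, H.-W. Lin, Quantum invariance under non-smooth toric flops of the simplest type, arXiv:2608.24066.

\bibitem[CR1]{CR0} W. Chen, Y. Ruan, Orbifold quantum cohomology, arXiv:math/0005198.

\bibitem[CR2]{CR} W. Chen, Y. Ruan, Orbifold Gromov-Witten theory, arXiv:math/0103156.

\bibitem[CG]{CG} T. Coates, A. Givental, Quantum Riemann-Roch, Lefschetz and Serre, Ann. of Math. 165 (2007).

\bibitem[CIJ]{CIJ} T. Coates, H. Iritani, Y. Jiang, The crepant transformation conjecture for toric complete intersections, Adv. Math. 329 (2018).

\bibitem[CoR]{CoR} T. Coates, Y. Ruan, Quantum cohomology and crepant resolutions: a conjecture, arXiv:0710.5901.

\bibitem[De]{De} P. Deligne, Th\'eorie de Hodge III, Publ. Math. IH\'ES 44 (1974).

\bibitem[Gi1]{Gi1} A. Givental, Gromov-Witten invariants and quantization of quadratic Hamiltonians, Mosc. Math. J. 1 (2001).

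\bibitem[Gi2]{Gi2} A. Givental, Symplectic geometry of Frobenius structures, in: Frobenius manifolds, Vieweg, 2004.

\bibitem[GP]{GP} T. Graber, R. Pandharipande, Localization of virtual classes, Invent. Math. 135 (1999).

\bibitem[GS]{GS} V. Guillemin, S. Sternberg, Birational equivalence in the symplectic category, Invent. Math. 97 (1989).

\bibitem[Ha]{Ha} B. Hassett, Moduli spaces of weighted pointed stable curves, Adv. Math. 173 (2003).

\bibitem[HMT]{HMT} C. Hertling, Yu. Manin, C. Teleman, An update on semisimple quantum cohomology and $F$-manifolds, Proc. Steklov Inst. Math. 264 (2009).

\bibitem[HLR]{HLR} J. Hu, T.-J. Li, Y. Ruan, Birational cobordism invariance of uniruled symplectic manifolds, Invent. Math. 172 (2008).

\bibitem[Ir1]{Ir1} H. Iritani, Shift operators and toric mirror theorem, Geom. Topol. 21 (2017).

\bibitem[Ir2]{Ir2} H. Iritani, Quantum cohomology of blowups, arXiv:2307.13555.

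\bibitem[ILLW]{ILLW} Y. Iwao, Y.-P. Lee, H.-W. Lin, C.-L. Wang, Invariance of Gromov-Witten theory under a simple flop, arXiv:0804.3816.

\bibitem[KKPY]{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, Birational invariants from Hodge structures and quantum multiplication, arXiv:2508.05105.

\bibitem[KM]{KM} M. Kontsevich, Yu. Manin, Relations between the correlators of the topological sigma-model coupled to gravity, Comm. Math. Phys. 196 (1998).

\bibitem[LLW]{LLW} Y.-P. Lee, H.-W. Lin, C.-L. Wang, Flops, motives and invariance of quantum rings, Ann. of Math. 172 (2010).

\bibitem[LR]{LR} A.-M. Li, Y. Ruan, Symplectic surgery and Gromov-Witten invariants of Calabi-Yau 3-folds, Invent. Math. 145 (2001).

\bibitem[Mc]{Mc} M. McLean, Birational Calabi-Yau manifolds have the same small quantum products, arXiv:1806.01752.

\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton, D. Zvonkine, Relations on $\om_{g,n}$ via 3-spin structures, J. Amer. Math. Soc. 28 (2015).

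\bibitem[R]{R} Y. Ruan, Surgery, quantum cohomology and birational geometry, arXiv:math/9810039.

\bibitem[Te]{Te} C. Teleman, The structure of 2D semi-simple field theories, Invent. Math. 188 (2012).

\bibitem[Ts]{Ts} H.-H. Tseng, Orbifold quantum Riemann-Roch, Lefschetz and Serre, Geom. Topol. 14 (2010).

\end{thebibliography}

\end{document}
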